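\documentclass[11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\Bf}{\mathbf{f}}
\newcommand{\Bg}{\mathbf{g}}
\newcommand{\Bh}{\mathbf{h}}
\newcommand{\fP}{\mathfrak{P}}
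\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\imp}{\mathrm{imp}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\chr}{char}

\begin{document}

\title[Main conjectures for Rankin--Selberg families]{Main conjectures for nearly ordinary Rankin--Selberg families: arbitrary Galois images and Eisenstein primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Euler system divisibility in the three-variable main conjecture for the Rankin--Selberg convolution of any two Hida families at a prime $p\geq5$. Nothing is assumed about Galois images, coefficient rings or local behaviour. We then show, with no assumption on $\mu$-invariants, that the truth of the full conjecture depends only on the two residual representations. Finally, we prove the full conjecture when both of them are reducible.
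\end{abstract}

\maketitle

\section{Introduction and set up}

This article concerns the Iwasawa main conjecture for the cyclotomic deformation of a product $\Bf_1\otimes\Bf_2$ of Hida families. B\"uy\"ukboduk and Ochiai \cite[Theorem C]{BO} proved one divisibility under a long list of hypotheses. We improve on their theorem in two steps.

The first step removes the hypotheses. We deform the Galois representation by tame characters, and we study the poles of the quotient of the analytic $p$-adic $L$-function by the algebraic one. A pole persists when a variable is added, whereas suitable new variables make the Selmer group smaller.

The second step is to decide when this quotient is a unit. The tame variables let us use congruences even if $\mu$-invariants are positive. The two reciprocity laws for Beilinson--Flach classes let us exchange $\Bf_1$ and $\Bf_2$. Used alternately, these tools reduce the Eisenstein case to the main conjecture for imaginary quadratic fields.

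\subsection{The main results}
Fix a prime $p\geq5$. A \emph{Hida family} will mean a primitive cuspidal ordinary family of tame level prime to $p$. Let $\Bf_1,\Bf_2$ be two such families, with tame levels $N_i$, normal coefficient rings $\II_i$, Galois representations $\TT_i\supset F^+\TT_i$, and semisimplified residual representations $\bar\rho_i$ over $\overline{\mathbb F}_p$. Let $\RR_0$ be the normalization of $\II_1\widehat\otimes\II_2$ and put $\RR=\RR_0[[\Gamma]]$, where $\Gamma$ is the Galois group of the cyclotomic $\ZZ_p$-extension of $\QQ$. Let $\widetilde\chi$ be the tautological character of $\Gamma$ and $\omega$ the Teichm\"uller character. For a \emph{branch} $a\in\ZZ/(p-1)$ put
$$\TT=\TT_1\otimes\TT_2\otimes\RR(\omega^{-a}\widetilde\chi^{-1}),\qquad F^+\TT=F^+\TT_1\otimes\TT_2\otimes\RR(\omega^{-a}\widetilde\chi^{-1}).$$
Let $\XX=H^1_{\mathcal F_{\rm Gr}^*}(\QQ,\TT^\vee(1))^\vee$ be the dual Greenberg Selmer group of \cite{BO}. Let $L_p(\Bf_1,\Bf_2)$ be the primitive three-variable $p$-adic $L$-function, and $H_{\Bf_1}$ the congruence divisor adapted to the lattice $\TT_1$. These are defined in \S\ref{ss:setup}.

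\begin{thma}[Theorem \ref{thm:div} and Corollary \ref{cor:CM}]
For all $\Bf_1$, $\Bf_2$ and $a$, the $\RR$-module $\XX$ is torsion and
$$\chr_\RR(\XX)\ \supset\ \bigl(H_{\Bf_1}\cdot L_p(\Bf_1,\Bf_2)\bigr).$$
\end{thma}

In \cite{BO} the prime $p$ is sufficiently large and the rings $\II_i$ are power series rings. The families are non-CM, not twisted conjugates, $p$-distinguished and residually full. Several local cohomology groups at $p$ must vanish, and there are conditions on the nebentypes which exclude two families through elliptic curves. Under these hypotheses $H_{\Bf_1}$ is Hida's congruence divisor. Moreover $L_p(\Bf_1,\Bf_2)$ divides the imprimitive $p$-adic $L$-function used there. So Theorem A contains \cite[Theorem C]{BO}.

The \emph{main conjecture} for $(\Bf_1,\Bf_2,a)$ asserts that the two ideals in Theorem A are equal.

\begin{thmb}[Theorem \ref{thm:inv}]
The truth of the main conjecture for $(\Bf_1,\Bf_2,a)$ depends only on $a$ and on the unordered pair $\{\bar\rho_1,\bar\rho_2\}$.
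\end{thmb}

\begin{thmc}[Theorem \ref{thm:main}]
If $\bar\rho_1$ and $\bar\rho_2$ are reducible, then on every branch
$$\chr_\RR(\XX)=\bigl(H_{\Bf_1}\cdot L_p(\Bf_1,\Bf_2)\bigr).$$
More generally, this holds if $\bar\rho_1$ and $\bar\rho_2$ become reducible over the same imaginary quadratic field in which $p$ splits.
\end{thmc}

Neither family in Theorem C needs to have complex multiplication. There is no condition on the levels, on the parity of the residual characters, or on their restrictions to $G_{\QQ_p}$. We do not prove the reverse divisibility for the remaining residual pairs. For each of those and each branch, Theorem B reduces it to a single pair of families.

\subsection{Related results}
The Beilinson--Flach Euler system and its reciprocity law are due to Lei--Loeffler--Zerbes \cite{LLZ} and Kings--Loeffler--Zerbes \cite{KLZ}. A one-variable divisibility under a big image hypothesis is \cite[Theorem 11.6.4]{KLZ}. Euler system arguments over normal Cohen--Macaulay rings and over Gorenstein rings were developed in \cite{OS} and \cite{BB}, still with hypotheses on the image.

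The closest work to our first step is that of Xu \cite{Xu}. It treats the prime above $p$ of the cyclotomic Iwasawa algebra, assuming absolute residual irreducibility but no big image. At the other primes it uses Rubin's theorem, and hence an element $\tau$ with $\dim V/(\tau-1)V=1$. Xu computes the Bockstein map of a tame character by means of scalar cochains and commutators, and attributes this device to a 2026 manuscript of OpenAI and to Fan--Wan; see \cite[\S\S1.5, 1.7]{Xu}. Our Proposition \ref{prop:first} is a version of the same computation. What we add is its use in several variables to exclude poles, over any normal base, with local conditions and without residual irreducibility. We patch with ultrafilters as in Sweeting \cite{Sw}. Quotients of Euler systems by determinantal bases, taken over all tame levels at once, are studied by Sakamoto--Kurihara \cite{SK}.

Our congruence arguments descend from Greenberg--Vatsal \cite{GV} and Emerton--Pollack--Weston \cite{EPW}, which rely on $\mu=0$. Jha--Shekhar--Vangala \cite{JSV} proved a congruence between the two sides of the cyclotomic Rankin--Selberg conjecture at an Eisenstein prime. Passing between two main conjectures through the two reciprocity laws is a known technique when one family has complex multiplication \cite{BSTW,CGS}. Castella--Grossi--Skinner \cite{CGS} used it for elliptic curves at Eisenstein primes. For lower bounds on Rankin--Selberg Selmer groups from automorphic congruences, see \cite{Wan,HP}.

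\subsection{General setup}\label{ss:setup}
Let $\oo$ be the ring of integers of a large finite extension of $\QQ_p$, with uniformizer $\varpi$. Let $v$ be the valuation with $v(p)=1$. We write $\kappa(P)$ for the residue field of a prime $P$, and $x\sim y$ if $x$ and $y$ differ by a unit. Frobenius elements are arithmetic.

Let $\Bf$ be a Hida family of tame level $N$, over a normal domain $\II$ finite over $\oo[[1+p\ZZ_p]]$. Let $M(\Bf)^*\supset F^+M(\Bf)^*$ be the module cut out of the ordinary cohomology of the curves $Y_1(Np^r)$ in \cite[\S7.2]{KLZ}. We let $\TT_\Bf$ be the reflexive hull of $M(\Bf)^*\otimes\II$, and $F^+\TT_\Bf$ the saturated $G_{\QQ_p}$-stable line with unramified quotient $F^-\TT_\Bf$. Let $\lambda_\Bf$ be the functional ``coefficient of $\Bf$'' on all ordinary $\II$-adic forms of tame level $N$, Eisenstein series included.

The class group of $\II$ is torsion \cite{Go}, and complex conjugation splits $\TT_\Bf$ into two modules of rank one. After a finite extension of $\II$, which does not affect our statements, we may therefore assume that $\TT_\Bf$ and $F^+\TT_\Bf$ are free, and that the inverse of the image of $\lambda_\Bf$ has a generator $h_\Bf\in\II$. Let $w_\Bf\in\II$ be the index of the image of $F^+M(\Bf)^*\otimes\II$ in $F^+\TT_\Bf$, and put
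$$H_\Bf=h_\Bf/w_\Bf .$$
The filtration of $M(\Bf)^*$ splits Hecke-equivariantly at any prime modulo which the two characters of $G_{\QQ_p}$ differ. Hence $w_\Bf$ lies in no height-one prime above $p$, and it is a unit if $\Bf$ is $p$-distinguished. We take $\oo$ so large that $\II_1\widehat\otimes_\oo\II_2$ is a domain and remains one when $\oo$ is enlarged.

Let $f,g$ be newforms of level prime to $p$ and weights $k>l$ whose $p$-stabilizations belong to $\Bf_1,\Bf_2$. We call such points \emph{crystalline}. Write $\alpha_f,\beta_f$ for the unit and non-unit roots of the Hecke polynomial at $p$, and likewise for $g$. If $l\leq s\leq k-1$ and $s-1\equiv a \bmod (p-1)$, the value of $L_p(\Bf_1,\Bf_2)$ at $(f,g,\chi_{\rm cyc}^{s-1})$ is
\begin{equation}\label{eq:interp}
\frac{\mathcal E(f,g,s)}{\bigl(1-\frac{\beta_f}{p\alpha_f}\bigr)\bigl(1-\frac{\beta_f}{\alpha_f}\bigr)}\cdot
\frac{\Gamma(s)\Gamma(s-l+1)\,L(f\otimes g,s)}{\pi^{2s-l+1}(-i)^{k-l}2^{2s+k-l}\langle f,f\rangle_{\Gamma_1(N_1)}},
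\end{equation}
where $\mathcal E(f,g,s)=\prod_{\gamma\in\{\alpha_g,\beta_g\}}(1-p^{s-1}/\alpha_f\gamma)(1-\beta_f\gamma/p^s)$. Hida's function $L_p^{\imp}$ satisfies the same formula with the naive Rankin series in place of $L(f\otimes g,s)$; see \cite{Hi88} and \cite[Theorems 2.7.4, 7.7.2]{KLZ}. Chen and Hsieh \cite{CH} construct the primitive function for every pair of families. From their work we use only that
\begin{equation}\label{eq:CH}
L_p(\Bf_1,\Bf_2)\in\RR\otimes_{\RR_0}\Frac\RR_0 .
\end{equation}
This function is non-zero, because some of the values \eqref{eq:interp} lie in the range of absolute convergence.

For a finite set of primes $\Sigma$ containing those dividing $pN_1N_2$, put
\begin{equation}\label{eq:E}
E=\prod_{q\in\Sigma\setminus\{p\}}\det\bigl(1-\Fr_q\mid H^1(I_q,\TT\otimes\Frac\RR_0)\bigr)\in\RR,\qquad L_p^\Sigma=E\cdot L_p .
\end{equation}
Then $L_p^\Sigma$ interpolates the $L$-values without their Euler factors at $\Sigma\setminus\{p\}$. The module $\XX$ is dual to the group of classes in $H^1(G_\Sigma,\TT^\vee(1))$ that vanish at $\Sigma\setminus\{p\}$ and in $H^1(\QQ_p,(F^+\TT)^\vee(1))$. Here $G_\Sigma$ is the Galois group of the maximal extension of $\QQ$ unramified outside $\Sigma$ and $\infty$. The module $\XX$ does not depend on $\Sigma$.

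\section{Selmer structures and tame deformations}\label{sec:selmer}

In this section $\Sigma$ is a finite set of primes containing $p$, and $D$ is a complete Noetherian local ring with finite residue field of characteristic $p$. We fix compatible roots of unity $\zeta_{p^n}$, a non-principal ultrafilter $\UU$ on the positive integers, and a Frobenius lift $\varphi\in G_{\QQ_p}$ that acts trivially on $\mu_{p^\infty}$.

\subsection{Auxiliary primes}
\begin{define}
An \emph{auxiliary prime} $\fl$ is a sequence of primes $\ell_n\notin\Sigma$ with $\ell_n\equiv1\bmod p^n$, each with a chosen place of $\overline\QQ$ above it, whose Frobenius elements tend to $\varphi$ in $G_\Sigma$. Define $\lambda_{\fl,n}:(\ZZ/\ell_n)^\times\to\ZZ/p^n$ by
$$t^{(\ell_n-1)/p^n}\equiv\zeta_{p^n}^{\lambda_{\fl,n}(t)}$$
modulo the chosen place. We regard it as a Galois character.
\end{define}

The letter $Q$ denotes a finite set of auxiliary primes whose $n$-th terms are distinct for each $n$. Let $m_n$ be the product of these terms, let $G_n=G_{\Sigma\cup\{\ell\mid m_n\}}$, and let $\GG_Q=\prod_nG_n$. Put
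$$D_Q=D[[\Gamma]][[X_\fl:\fl\in Q]],\qquad \Psi=\widetilde\chi^{-1}\prod_{\fl\in Q}(1+X_\fl)^{\lambda_\fl}.$$
For a finitely generated $D$-module $T$ with continuous $G_\Sigma$-action, put $T_Q=T\otimes_DD_Q(\Psi)$. Every finite quotient of $T_Q$ is a $G_n$-module for large $n$. For $M=T_Q$, and for modules obtained from it by linear algebra, put
$$C^\bullet(\GG_Q,M)=\varprojlim_k\ \prod_\UU C^\bullet(G_n,M/\mm^kM),$$
where $\prod_\UU$ is the ultraproduct. Local cochains at $\Sigma$ and at $Q$ are defined in the same way. At a prime $q\in\Sigma$ they compute the continuous cohomology for the limiting action of $G_{\QQ_q}$.

We recall the formal properties of this construction; compare \cite{Sw}. The functor $C^\bullet(\GG_Q,-)$ is exact by the Artin--Rees lemma, so it commutes with tensor products by finitely generated modules. By d\'evissage, the order of $H^i(G_n,M/\mm^kM)$ is bounded independently of $n$. Hence $H^i(\GG_Q,M)=\varprojlim_k\prod_\UU H^i(G_n,M/\mm^kM)$, and this module is finitely generated. A cochain is determined by the function that it defines on a power of $\GG_Q$. Cup products, local invariants and the reciprocity law pass to the limit. In particular, $H^2(\GG_Q,M(1))$ embeds in $\bigoplus_{\Sigma\cup Q}M$ when the action on $M$ is trivial.

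\subsection{Selmer complexes}
Let $T$ and $T^+$ be free over $D$, with a $G_{\QQ_p}$-equivariant map $T^+\to T$. The complex
$$\bC_Q=\mathrm{Cone}\bigl(C^\bullet(\GG_Q,T_Q)\oplus C^\bullet(\QQ_p,T^+_Q)\to C^\bullet(\QQ_p,T_Q)\bigr)[-1]$$
is perfect over $D_Q$. It is compatible with base change and with exact sequences. If it is generically acyclic, we let $A_Q$ generate its inverse determinant inside the total ring of fractions of $D_Q$.

For $Q\subset Q'$, write $x\mapsto x(0)$ for the map $D_{Q'}\to D_Q$ that kills the new variables. The cone of $\bC_Q\to\bC_{Q'}\otimes D_Q$ is the sum, over the new primes $\fl$, of the complexes $\Fr_\fl-1:T_Q\to T_Q$ in degrees $1$ and $2$. Suppose that $D$ is a domain and
\begin{equation}\label{eq:Fr}
\det(1-\varphi\mid T)\neq0 .
\end{equation}
Then $e_{Q'/Q}=\prod_{\fl\in Q'\setminus Q}\det(1-\Fr_\fl\mid T_Q)$ is non-zero, as one sees by setting all $X_\fl=0$. So if $\bC_Q$ is generically acyclic, then so is $\bC_{Q'}$, and
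\begin{equation}\label{eq:Anorm}
A_{Q'}(0)\sim e_{Q'/Q}\,A_Q .
\end{equation}

\begin{lemma}\label{lem:local}
Assume \eqref{eq:Fr}. Let $\fP$ be a height-one prime of $D_Q$ and $\kappa=\kappa(\fP)$. Then neither $\kappa$ nor $\kappa(1)$ is a $G_{\QQ_p}$-subquotient of $T_Q\otimes\kappa$.
\end{lemma}
\begin{proof}
Otherwise $\fP$ contains the non-zero element $\det(1-\varphi\mid T_Q)$ of $D[[X_\fl:\fl\in Q]]$, so $\fP$ is extended from a prime $P$ of this ring. A generator of $\Gamma$ is then transcendental over $\kappa(P)$. So are the eigenvalues on $T_Q\otimes\kappa$ of an element of $I_p$ that lifts it. This is a contradiction.
\end{proof}

Suppose in addition that $D$ is normal, that $T^+$ is a direct summand of $T$ in codimension one, and that $\bC_Q$ is generically acyclic. By the lemma, $\bC_Q$ is given at each height-one prime $\fP$ by a square matrix in degrees $1$ and $2$. Thus
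\begin{equation}\label{eq:Aint}
\ord_\fP A_Q=\len H^2(\bC_Q)_\fP,\qquad\text{and so}\quad A_Q\in D_Q .
\end{equation}

Now let $D$ be any domain. A \emph{pair} $(V,V^+)$ over $D$ consists of a representation $V$ of $G_\Sigma$ over $\Frac D$, spanned by a continuous finitely generated $D$-lattice, and a $G_{\QQ_p}$-stable subspace $V^+$. Its \emph{core rank} is
$$r(V,V^+)=\dim V^+-\dim H^0(\mathbb R,V).$$
Subquotients of $V$ inherit the structure of a pair, and $r$ is additive. We call a pair \emph{neutral} if, after a finite extension of $D$, it has a composition series whose factors are absolutely irreducible of core rank $0$.

Call a prime $\fP$ of $D_Q$ \emph{horizontal} if $\fP\cap D=0$. Let $\bS_Q(V,V^+)$ be the Selmer complex \cite{Nek} of $V_Q$ over $D_Q\otimes_D\Frac D$, with the condition $V^+$ at $p$, the unramified condition at $\Sigma\setminus\{p\}$, and no condition at $Q$. It is perfect and commutes with base change, because $V^{I_q}$ is a direct summand of the vector space $V$. For horizontal $\fP$, put $V(\fP)=V_Q\otimes\kappa(\fP)$. Let $h^i(\fP)$ be the dimension of the $i$-th cohomology of the fibre of $\bS_Q(V,V^+)$ at $\fP$.

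\begin{define}
A horizontal prime $\fP$, with residue field $\kappa$, is \emph{admissible} if
\begin{itemize}
\item[(a)] some $1+X_\fl$ has infinite order in $\kappa^\times$;
\item[(b)] the local cohomology of $V(\fP)$ vanishes at every $\fl\in Q$;
\item[(c)] neither $\kappa$ nor $\kappa(1)$ is a $G_{\QQ_p}$-subquotient of $V(\fP)$.
\end{itemize}
\end{define}

At an admissible prime the fibre has cohomology only in degrees $1$ and $2$. Its $H^1$ is the Selmer group $\Sel(V(\fP))\subset H^1(\GG_Q,V(\fP))$. With the orthogonal conditions on the dual, we have
\begin{equation}\label{eq:PT}
h^2(\fP)=\dim\Sel\bigl(V(\fP)^*(1)\bigr),\qquad h^1(\fP)-h^2(\fP)=r(V,V^+).
\end{equation}
Over a local field these identities follow in the limit from Poitou--Tate duality and the Euler characteristic formula for the groups $G_n$. In general one spreads out the complexes and specializes to a local field. This is possible because fibre dimensions are constant on a dense open subset of $\operatorname{Spec}D_Q/\fP$.

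\subsection{Variation to first order}\label{ss:first}
Fix an admissible prime $\fP$, and fix $\fl$ as in (a). Let $\tau\in\GG_Q$ be a sequence of inertia elements at the $\ell_n$ with $\lambda_{\fl,n}(\tau_n)=1$. It acts on $V(\fP)$ by the scalar $u=1+X_\fl$, and on $V(\fP)^*(1)$ by $u^{-1}$. The group
$$\NN=\prod_n\ker\bigl(G_n\to G_\Sigma\times(\ZZ/p^n)^Q\bigr)$$
acts trivially on both spaces. For $g,g'\in\NN$ define a bilinear form on $\Sel(V(\fP))\times\Sel(V(\fP)^*(1))$ by
$$B_{g,g'}(x,y)=\langle x(g),y(g')\rangle-\langle x(g'),y(g)\rangle .$$

\begin{lemma}\label{lem:B}
If $V(\fP)$ is irreducible and $x,y\neq0$, then $B_{g,g'}(x,y)\neq0$ for some $g,g'\in\NN$.
\end{lemma}
\begin{proof}
Replacing $g$ by $\tau g\tau^{-1}$ multiplies the two terms of $B_{g,g'}$ by $u$ and $u^{-1}$. So if all the values vanish, then $\langle x(g),y(g')\rangle=0$ for all $g,g'$. The spans of $x(\NN)$ and $y(\NN)$ are then orthogonal subrepresentations, and one of them is zero. But restriction to $\NN$ is injective on $H^1$ by Sah's lemma, since $\tau$ is central in $\GG_Q/\NN$ and $u\neq1$.
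\end{proof}

Since $u$ has infinite order, we can choose an integer $j$ such that $\sigma=\varphi\tau^j$ does not have the eigenvalue $1$ on $V(\fP)$. Let $g_i,g_i'\in\NN$ for $1\leq i\leq t$. Put $\gamma_0=1$, $\gamma_i=[g_i,g_i']$ and $B_i=B_{g_i,g_i'}$.

The group $G_n$ has finitely many quotients of order at most $p^{2n}$. By Chebotarev's theorem there are new auxiliary primes $\fl_0,\dots,\fl_t$ such that the $n$-th Frobenius of $\fl_i$ agrees with $(\sigma\gamma_i)_n$ in all of these quotients. The $\gamma_i$ act trivially on the Kummer fields $\QQ(\mu_{p^n},q^{1/p^n})$. Therefore
\begin{equation}\label{eq:kummer}
\lambda_{\fl_0,n}(q)=\dots=\lambda_{\fl_t,n}(q)\qquad\text{for all primes $q\in\Sigma$ and $q\mid m_n$.}
\end{equation}
Put $Q'=Q\cup\{\fl_0,\dots,\fl_t\}$, $X_i=X_{\fl_i}$ and $\fN=(\fP,X_0,\dots,X_t)$. By the choice of $\sigma$, the fibre of $\bS_{Q'}$ at $\fN$ is the fibre of $\bS_Q$ at $\fP$. So the localization of $\bS_{Q'}$ at $\fN$ is given by an $h^2(\fP)\times h^1(\fP)$ matrix $\bM$ with entries in the maximal ideal. For $\mathbf a\in\kappa^{t+1}$, let $\partial_{\mathbf a}$ denote $\sum a_i\,\partial/\partial X_i$ followed by evaluation at $\fN$.

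\begin{prop}\label{prop:first}
If $\sum_{i=0}^ta_i=0$ and $\partial_{\mathbf a}\bM=0$, then $\sum_{i=1}^ta_iB_i=0$.
\end{prop}
\begin{proof}
Let $x$ and $y$ be Selmer classes. As $\sigma-1$ is invertible on both spaces, we may represent them by cocycles with $x(\sigma)=0$ and $y(\sigma)=0$. All local invariants of $x\cup y$ vanish, so $x\cup y=dz$ for a cochain $z$ with values in $\kappa(1)$. This identity gives
\begin{equation}\label{eq:z}
z(\sigma\gamma_i)=z(\sigma)+z(\gamma_i),\qquad z(\gamma_i)=z(g_ig_i')-z(g_i'g_i)=-B_i(x,y)\quad(i\geq1).
\end{equation}
Clear denominators and reduce modulo $\mm^k$. Then $x,y,z$ are entries of a representation of $G_n$ whose image has order bounded independently of $n$. Hence their values on the Frobenius of $\fl_i$ are their values on $\sigma\gamma_i$. In particular $x$ and $y$ vanish on the decomposition group of $\fl_i$.

Put $\chi=\sum a_i\lambda_{\fl_i}$. The substitution $X_i\mapsto a_i\epsilon$, with $\epsilon^2=0$, deforms $V(\fP)$ by the character $1+\epsilon\chi$, and it kills $\bM$. So $x$ lifts to a Selmer cocycle $x+\epsilon x_1$ on $\GG_{Q'}$. We have $dx_1=-\chi\cup x$. It follows that
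$$\xi=x_1\cup y-\chi\cup z$$
is a $2$-cocycle with values in $\kappa(1)$. We compute its local invariants.

At a place of $\Sigma\cup Q$, the character $\chi$ vanishes on the decomposition group by \eqref{eq:kummer}. There $x_1$ is a cocycle that satisfies the local condition, so the invariant of $\xi$ is $0$. At $\fl_i$ we have $\xi=-\chi\cup z$, and $z$ is an unramified homomorphism. By the definition of $\lambda_{\fl_i}$, the invariant is $\pm a_iz(\sigma\gamma_i)$, with a sign independent of $i$. The reciprocity law gives $\sum_ia_iz(\sigma\gamma_i)=0$, and we conclude by \eqref{eq:z}.
\end{proof}

\begin{cor}\label{cor:drop}
Suppose that $\fP$ is admissible, $V(\fP)$ is irreducible and $h^2(\fP)>0$.
\begin{enumerate}
\item If $r(V,V^+)\geq0$, we can choose $Q'$ with $t=1$ so that $h^2(\fP^\flat)<h^2(\fP)$. Here $\fP^\flat=(\fP,Y)$ and $Y=(1+X_0)(1+X_1)-1$.
\item If $r(V,V^+)\geq1$, $D$ is normal and $\fP$ has height one, we can choose $Q'$ with $t=2$ so that $h^2(\fP')<h^2(\fP)$ for every height-one prime $\fP'\subset\fN$.
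\end{enumerate}
\end{cor}
\begin{proof}
At a prime contained in $\fN$ we have $h^2\leq h^2(\fP)$. Equality holds exactly when the prime contains all entries of $\bM$.

(1) By \eqref{eq:PT} and Lemma \ref{lem:B} we can take $B_1\neq0$. The derivation $\partial_{(-1,1)}$ kills $\fP^\flat$, but it does not kill $\bM$, by Proposition \ref{prop:first}.

(2) Suppose that all the forms $B_{g,g'}$ were multiples of a single one. Since $h^1(\fP)>h^2(\fP)$, some $x\neq0$ would lie in all their left kernels, against Lemma \ref{lem:B}. So we can take $B_1$ and $B_2$ linearly independent. The local ring at $\fN$ is regular, so $\fP'$ has a generator $\pi'$ there. Choose $\mathbf a\neq0$ in $\kappa^3$ with $\sum a_i=0$ and $\partial_{\mathbf a}\pi'=0$. If $\pi'$ divided $\bM$, then $\partial_{\mathbf a}\bM=0$, and so $a_1B_1+a_2B_2=0$. This is impossible.
\end{proof}

\begin{cor}\label{cor:generic}
Let finitely many neutral pairs be given, possibly over different domains. Every $Q$ is contained in a set $Q'$ for which all their complexes $\bS_{Q'}$ are generically acyclic.
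\end{cor}
\begin{proof}
At the zero prime the local cohomology at $\Sigma\setminus\{p\}$ vanishes, because of the cyclotomic variable. By d\'evissage we may thus assume that the pairs are absolutely irreducible. The zero prime is admissible as soon as $Q\neq\emptyset$. If $h^2(0)>0$ for one of the pairs, apply Corollary \ref{cor:drop}(1) to it, with $\sigma-1$ invertible for all the pairs. By semicontinuity, the generic value of $h^2$ drops for this pair and does not grow for the others. Repeat until all these values are zero, and use \eqref{eq:PT}.
\end{proof}

\section{The bound from a locally restricted Euler system}\label{sec:bound}

Let $D$ be a normal domain. Let $T^+\subset T$ be free $D$-modules as above, with $T^+$ a direct summand in codimension one. Let $(V,V^+)$ be the associated pair, and let $V^{++}\supset V^+$ be a $G_{\QQ_p}$-stable subspace with $\dim V^{++}/V^+=1$.

A \emph{Frobenius polynomial} is a Laurent polynomial $b$ over $D$ in variables indexed by $\Sigma\setminus\{p\}$. We write $b_Q\in D_Q$ for its value at the elements $\Psi(\Fr_q)$. The Euler factor $E_Q$, defined for $V_Q$ as in \eqref{eq:E}, is of this form.

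\begin{thm}\label{thm:bound}
Assume that $V$ is absolutely irreducible, that $r(V,V^+)=0$, and that \eqref{eq:Fr} holds. Suppose given a Frobenius polynomial $b$ with $b_\emptyset\neq0$, and elements $L_Q\in D_Q$ for all $Q$, with the following properties.
\begin{itemize}
\item[(L1)] $L_\emptyset\neq0$, and $L_{Q'}(0)\sim e_{Q'/Q}L_Q$ whenever $Q\subset Q'$.
\item[(L2)] At every horizontal height-one prime not containing $b_Q$, the element $L_Q$ kills the cokernel of
$H^1(\bS_Q(V,V^{++}))\to H^1(\QQ_p,(V^{++}/V^+)_Q)$.
\end{itemize}
Then $\bC_Q$ is generically acyclic for every $Q$. Every pole of $\vartheta_Q=E_QL_Q/A_Q$ is of the form $PD_Q$, where $P$ is a height-one prime of $D$ for which the pair $(T\otimes\kappa(P),T^+\otimes\kappa(P))$ is not neutral.
\end{thm}

\begin{proof}
Until Step 3 we consider only sets $Q$ with $|Q|\geq2$ for which $\bC_Q$ is generically acyclic. They exist by Corollary \ref{cor:generic}, and any larger set is again of this kind. We begin with two observations.

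First, \emph{poles persist}. By (L1) and \eqref{eq:Anorm} we have $\vartheta_{Q'}(0)\sim\vartheta_Q$. So if $\vartheta_Q$ has a pole at $\fP$, then $\vartheta_{Q'}$ is not in the local ring at the prime $\fN$ generated by $\fP$ and the new variables. By normality it has a pole at a height-one prime $\fP'\subset\fN$.

Second, every horizontal height-one prime $\fP$ is admissible. Condition (a) holds because $|Q|\geq2$, and (c) is Lemma \ref{lem:local}. For (b), if $X_\fl\notin\fP$, then inertia at $\fl$ acts by a non-trivial scalar. Otherwise $\fP=(X_\fl)$, and $\Fr_\fl-1$ is invertible by \eqref{eq:Fr}. Comparing the local conditions at $\Sigma\setminus\{p\}$ in $\bC_Q$ and $\bS_Q$, we obtain
\begin{equation}\label{eq:ord}
\ord_\fP\vartheta_Q=\ord_\fP L_Q-\len H^2(\bS_Q(V,V^+))_\fP .
\end{equation}

\emph{Step 1: every horizontal pole contains $b_Q$.} If not, choose a counterexample $(Q,\fP)$ that minimizes $h^2(\fP)$ for the pair $(V,V^{++})$. This pair has core rank $1$. If $h^2(\fP)>0$, then Corollary \ref{cor:drop}(2) and persistence give a pole $\fP'\subset\fN$ with smaller $h^2$. It is horizontal and does not contain $b_{Q'}$, since the same is true of $\fN$. This contradicts minimality.

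So $h^2(\fP)=0$, and $H^2(\bS_Q(V,V^+))_\fP$ is the cokernel in (L2). It is cyclic, because the local $H^1$ is free of rank one at $\fP$ by (c). Its length is therefore at most $\ord_\fP L_Q$. By \eqref{eq:ord}, $\fP$ is not a pole.

\emph{Step 2: there is no horizontal pole.} If there is one, choose $(Q,\fP)$ that minimizes $h^2(\fP)$ for the pair $(V,V^+)$. By \eqref{eq:ord} this number is positive. Take $Q'$ as in Corollary \ref{cor:drop}(1), and let $\fP'\subset\fN$ be a pole of $\vartheta_{Q'}$. By Step 1 it contains $b_{Q'}$. By \eqref{eq:kummer}, $b_{Q'}$ is a non-zero element of the subring $D_Q[[Y]]$ of $D_{Q'}=D_Q[[Y]][[X_1]]$. Hence $\fP'$ is extended from this subring, and so $\fP'\subset\fP^\flat$. Then $h^2(\fP')\leq h^2(\fP^\flat)<h^2(\fP)$, a contradiction.

\emph{Step 3: generic acyclicity.} Localize $D_Q$ at the horizontal prime $(X_\fl:\fl\in Q)$. There $\vartheta_Q$ is integral by Step 2, and $E_QL_Q$ is a unit by (L1). The fibre of $\bC_Q$ is the generic fibre of $\bC_\emptyset$, which has cohomology only in degrees $1$ and $2$. So $\bC_Q$ is given by a square matrix, and its determinant $A_Q$ divides a unit. Hence $\bC_\emptyset$ is generically acyclic, and so is every $\bC_Q$. By persistence, Step 2 now holds for all $Q$.

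\emph{Step 4: the other primes.} A height-one prime that is not horizontal has the form $PD_Q$. If it is a pole, then by persistence and Step 2 the prime $PD_{Q'}$ is a pole for every $Q'\supset Q$. Suppose that the pair at $P$ is neutral. Corollary \ref{cor:generic}, applied over $D/P$, gives $Q'$ such that $\bC_{Q'}$ is acyclic at $PD_{Q'}$. Then $A_{Q'}$ is a unit there, a contradiction.
\end{proof}

\section{Nearly ordinary families of Rankin--Selberg convolutions}\label{sec:RS}

We apply Section \ref{sec:bound} with $D=\RR_0$, $T=\TT_1\otimes\TT_2(\omega^{-a})$ and $T^+=F^+\TT_1\otimes\TT_2(\omega^{-a})$. The space $V^{++}$ is spanned by $T^+$ and $\TT_1\otimes F^+\TT_2(\omega^{-a})$. We write $\RR_Q$ for $D_Q$.

The eigenvalues of $\varphi$ on $T$ are constant multiples of $a_p(\Bf_1)^{\pm1}a_p(\Bf_2)^{\pm1}$. The element $a_p(\Bf_i)$ is not constant, as its crystalline values are Weil numbers of varying weights. So \eqref{eq:Fr} holds. If $\bC_\emptyset$ is generically acyclic, then Poitou--Tate duality, Lemma \ref{lem:local} and \eqref{eq:Aint} show that $\XX$ is torsion with characteristic ideal $(A_\emptyset/E)$. In that case we put
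$$\theta(\Bf_1,\Bf_2)=H_{\Bf_1}L_p^\Sigma(\Bf_1,\Bf_2)/A_\emptyset .$$
Theorem A says that this element lies in $\RR$. The main conjecture says that it is a unit.

\subsection{Reduction modulo height-one primes}
\begin{lemma}\label{lem:irr}
Let $\Bf$ be a Hida family. Let $P\subset\II$ be zero or a height-one prime above $p$. Then $V_\Bf(P)=\TT_\Bf\otimes\kappa(P)$ is absolutely irreducible. If it is induced from a quadratic field $K$, then $K$ is imaginary, $p$ splits in $K$, and $F^+$ is one of the two $G_K$-stable lines.
\end{lemma}
\begin{proof}
The group $I_p$ acts trivially on $F^-$, and on $F^+$ by a character of infinite order. Irreducibility for $P=0$ is well known. Let $P\mid p$, and suppose that $V_\Bf(P)$ has constituents $\psi_0,\psi_1$, with $\psi_0$ unramified at $p$. They are defined over $\kappa(P)$, since the representation is odd.

Ribet's lemma \cite[Proposition 2.1]{Ri} gives a lattice over $\II_P$ whose reduction is a non-split extension with subobject $\psi_0$. The line $F^+$ splits this extension over $\QQ_p$. The character $\psi=\psi_0/\psi_1$ is trivial over the cyclotomic $\ZZ_p$-extension $F_\infty$ of some abelian field. By Sah's lemma the extension class restricts to a non-zero homomorphism $G_{F_\infty}\to\kappa(P)$, unramified outside $\Sigma\setminus\{p\}$. Its image is finite, by the Ferrero--Washington theorem \cite{FW} and because $F_\infty$ has finitely many places above $\Sigma$. But the image is stable under multiplication by the values of $\psi$, which has infinite order. This is absurd.

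Suppose now that $V_\Bf(P)=\Ind_K\psi$. The two characters of $G_{\QQ_p}$ differ on every open subgroup of $I_p$. So $G_{\QQ_p}$ cannot exchange the two $G_K$-stable lines. Hence $p$ splits, and $F^+$ is one of these lines. The character $\psi$ has infinite order and is unramified at one prime above $p$. A real quadratic field has no such character.
\end{proof}

\begin{lemma}\label{lem:neutral}
Let $P$ be as in Lemma \ref{lem:irr}. Let $W$ be a representation of rank at most two over a complete local domain containing $\II/P$. Then the pair $(V_\Bf(P)\otimes W,F^+\otimes W)$ is neutral.
\end{lemma}
\begin{proof}
Put $U=V_\Bf(P)$, and extend scalars as needed. The twist of $U$ by a character has core rank $0$, so we may assume that $W$ is irreducible of dimension two. Then $U\otimes W$, $\Ad^0U$ and $\Ad^0W$ are semisimple, by \cite{Se} in characteristic $p$. If $U\otimes W$ is irreducible, we are done. Otherwise $\Ad^0U$ and $\Ad^0W$ have a common constituent.

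Suppose that $\Ad^0U$ is irreducible. Then $W\cong U^*\otimes\xi$ for a character $\xi$, and $U\otimes W=(\Ad^0U\oplus1)\otimes\xi$. The subspace $F^+\otimes W$ meets the first summand in a line and the second in $0$. If $\xi$ is even, the first summand has core rank $0$. If $\xi$ is odd, the second has. In each case the quotient has core rank $0$ as well.

Suppose that $\Ad^0U$ is reducible. Then $U=\Ind_K\psi$, and the constituents of $\Ad^0U$ are the quadratic character $\varepsilon_K$ and a plane of determinant $\varepsilon_K$. So $\varepsilon_K$ occurs in $\Ad^0W$, and $W$ is induced from $K$. By Lemma \ref{lem:irr}, the pair is a sum of two pairs $\Ind_K\psi'$, in each of which the subspace is an inducing line. Complex conjugation exchanges the two inducing lines, so each summand has core rank $0$. A reducible summand contains an odd character. Its line is not an inducing line, so it has core rank $0$.
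\end{proof}

\subsection{Beilinson--Flach elements and tame twists}
Fix a prime $c\nmid6pN_1N_2$ and assume that $c\in\Sigma$. For square-free $m$ prime to $\Sigma$, let $\Delta_m$ be the maximal $p$-quotient of $(\ZZ/m)^\times$. Put $\TT_{(m)}=\TT\otimes\ZZ_p[\Delta_m]$, with the tautological Galois action on the second factor. Frobenius polynomials can be evaluated in $\RR[\Delta_m]$. There is one, say $E'$, such that $L_p^\Sigma=E'L_p^\imp$ for $(\Bf_1,\Bf_2)$ and for all its twists by characters of $\Delta_m$. We write $F^{-+}$ for the subquotient given by $F^-\TT_1\otimes F^+\TT_2$, and $F^{++}$ for the submodule that spans $V^{++}$.

We use the following results, none of which needs a residual hypothesis.
\begin{itemize}
\item[(K1)] There are classes $\mathrm{BF}_m\in H^1(G_{\Sigma\cup\{\ell\mid m\}},\TT_{(m)})$ whose restrictions at $p$ come from $F^{++}$ \cite[\S8.1, Proposition 8.1.7]{KLZ}. Exchanging $\Bf_1$ and $\Bf_2$ changes them by a sign \cite[\S2.7]{LLZ}.
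\item[(K2)] The image of $\mathrm{BF}_{m\ell}$ at level $m$ is $P_\ell\,\mathrm{BF}_m$, where $P_\ell\in\RR[\Delta_m]$ is congruent modulo $\ell-1$ to a unit times $\det(1-\Fr_\ell\mid\TT_{(m)})$ \cite[Theorem 3.4.1]{LLZ}.
\item[(K3)] Perrin-Riou's logarithm, paired with $h_{\Bf_1}\eta_{\Bf_1}\otimes\omega_{\Bf_2}$, is a map $\Col:H^1(\QQ_p,F^{-+}\TT)\to w_{\Bf_2}^{-1}\RR$. It exists for all twists by unramified pro-$p$ characters, and it is continuous and functorial in the coefficients. For $T_Q$ it is an isomorphism at every height-one prime. It takes integral values on classes coming from $M(\Bf_1)^*\otimes M(\Bf_2)^*$, such as $\mathrm{BF}_m$. See \cite[Theorems 8.2.3, 8.2.8]{KLZ}. The maps $\eta_{\Bf_1}$ and $\omega_{\Bf_2}$ come from Ohta's isomorphisms \cite[Proposition 10.1.1]{KLZ}; on $M(\Bf_i)^*$ their images are the image of $\lambda_{\Bf_1}$ and $\II_2$, respectively.
\item[(K4)] $\Col(\mathrm{BF}_1)\sim\nu\,h_{\Bf_1}L_p^\imp(\Bf_1,\Bf_2)$, where $\nu=c^2-u_c\Psi(\Fr_c)^{-2}$ and $u_c\in\RR_0^\times$ is symmetric in the two families \cite[Theorem 10.2.2]{KLZ}.
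\end{itemize}

\begin{lemma}\label{lem:twist}
If $\chi$ is a character of $\Delta_m$ of conductor $m$, then
$$\chi(\Col(\mathrm{BF}_m))\sim\chi(\nu)\,h_{\Bf_1}L_p^\imp(\Bf_1,\Bf_2\otimes\chi).$$
\end{lemma}
\begin{proof}
Let $\Xi_{M,N,j}$ be the push-forward of the Siegel unit ${}_cg_{0,1/M^2N}$ along the map $Y_1(M^2N)\to Y_1(N)^2$, $z\mapsto(z,z+j/M)$ \cite[\S2.7]{LLZ}. Galois conjugation permutes the $j$. For a common tame level $N$, the class $\mathrm{BF}_m$ is obtained from the $\Xi_{mp^r,Np^t,1}$ by dividing by $(a_p(\Bf_1)a_p(\Bf_2))^r$ and passing to the limit over $r$ and $t$.

Let $\iota_j:Y_1(m^2Np^t)\to Y_1(Np^t)$ be the map $z\mapsto z+j/m$, and put $R_\chi=\sum_{j\bmod m}\chi^{-1}(j)\,\iota_{j*}$. Write $1/mp^r=u/p^r+u'/m$ with $u,u'\in\ZZ$. The definitions give
$$\sum_{\substack{j\bmod mp^r\\ j\equiv1\ (p^r)}}\chi^{-1}(j)\,\Xi_{mp^r,Np^t,j}=\chi(p)^{-r}\,(\iota_{0*}\times R_\chi)\,\Xi_{p^r,m^2Np^t,u}.$$
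The transpose of $R_\chi$ sends an eigenform $g$ to a Gauss sum times $g\otimes\chi$. The Gauss sum is a $p$-adic unit. So $R_\chi$ induces a map $M(\Bf_2\otimes\chi)^*\to M(\Bf_2)^*\otimes\chi$ under which $\omega_{\Bf_2}$ pulls back to a unit times $\omega_{\Bf_2\otimes\chi}$; this can be checked at classical points. The factor $\chi(p)^{-r}$ accounts for the relation $a_p(\Bf_2\otimes\chi)=\chi(p)a_p(\Bf_2)$. The index $u\equiv m^{-1}\bmod p^r$ contributes a group-like unit. Thus $\chi(\mathrm{BF}_m)$ is a unit times the image of the class $\mathrm{BF}_1$ of $(\Bf_1,\Bf_2\otimes\chi)$. Now apply (K4) to that pair.
\end{proof}

\begin{prop}\label{prop:L}
Put $b=\nu E$. There are elements $L_m\in\RR[\Delta_m]$ with $E'\Col(\mathrm{BF}_m)=bL_m$. Their limits $L_Q=\lim_\UU L_{m_n}\in\RR_Q$ satisfy \textup{(L1)} and \textup{(L2)}.
\end{prop}
\begin{proof}
The power series $b\in\RR_0[\Delta_m][[\Gamma]]$ is non-zero modulo the maximal ideal of $\RR_0[\Delta_m]$. So $\RR[\Delta_m]/(b)$ is finite free over $\RR_0[\Delta_m]$. Divisibility by $b$ can therefore be tested over $\Frac\RR_0$, one character at a time. It then follows from (K2), Lemma \ref{lem:twist}, and \eqref{eq:CH} for the pairs $(\Bf_1,\Bf_2\otimes\chi)$. We note that
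\begin{equation}\label{eq:Lchi}
\chi(EL_m)\sim h_{\Bf_1}L_p^\Sigma(\Bf_1,\Bf_2\otimes\chi)\qquad\text{if $\chi$ has conductor $m$.}
\end{equation}

The limit $L_Q$ is formed with the maps $\RR[\Delta_{m_n}]\to\RR_Q/\mm^k$ given by $\prod(1+X_\fl)^{\lambda_{\fl,n}}$. Since $\ell_n\to1$ in $\ZZ_p$, (K2) gives (L1). In the same way the $\mathrm{BF}_{m_n}$ have a limit $\mathrm{BF}_Q\in H^1(\GG_Q,T_Q)$, whose restriction at $p$ comes from $F^{++}$. By (K3),
\begin{equation}\label{eq:ColQ}
E'_Q\Col(\mathrm{BF}_Q)=b_QL_Q .
\end{equation}
Let $\fP$ be a horizontal height-one prime not containing $b_Q$. As $E_Q\notin\fP$, the conditions at $\Sigma\setminus\{p\}$ are vacuous at $\fP$. So $\mathrm{BF}_Q$ lies in $H^1(\bS_Q(V,V^{++}))_\fP$. Since $\Col$ is an isomorphism at $\fP$, \eqref{eq:ColQ} gives (L2).
\end{proof}

\subsection{The divisibility}
When $\bC_Q$ is generically acyclic, put $\theta_Q(\Bf_1,\Bf_2)=E_QL_Q/(w_{\Bf_1}A_Q)$. Thus $\theta_\emptyset\sim\theta$.

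\begin{prop}\label{prop:sym}
If $\bC_Q$ is generically acyclic for both $(\Bf_1,\Bf_2)$ and $(\Bf_2,\Bf_1)$, then $\theta_Q(\Bf_1,\Bf_2)\sim\theta_Q(\Bf_2,\Bf_1)$.
\end{prop}
\begin{proof}
Localize at a height-one prime $\fP$ of $\RR_Q$. Let $\bC_Q^{++}$ be defined like $\bC_Q$, with $F^{++}$ in place of $T^+$. By Lemma \ref{lem:local} there is an exact sequence
$$0\to H^1(\bC_Q^{++})\to H^1(\QQ_p,F^{-+}T_Q)\to H^2(\bC_Q)\to H^2(\bC_Q^{++})\to0 .$$
Together with (K3), \eqref{eq:Aint} and \eqref{eq:ColQ}, it gives
$$\ord_\fP\theta_Q=\len\bigl(H^1(\bC_Q^{++})/\mathrm{BF}_Q\bigr)-\len H^2(\bC_Q^{++})-\ord_\fP\bigl(w_{\Bf_1}w_{\Bf_2}\nu_Q/E'_Q\bigr).$$
Each term on the right is symmetric in the two families.
\end{proof}

We call $(\Bf_1,\Bf_2)$ a \emph{CM pair} if both families have complex multiplication by the same field.

\begin{thm}\label{thm:div}
Suppose that $(\Bf_1,\Bf_2)$ is not a CM pair. For every $Q$ the complex $\bC_Q$ is generically acyclic and $\theta_Q\in\RR_Q$. Moreover $\theta_Q$ is a unit if and only if $\theta$ is.
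\end{thm}
\begin{proof}
If $V$ were not absolutely irreducible, the generic adjoint representations of the two families would share a constituent. In a constituent of dimension at least two, $I_p$ acts through the weight character of the family, and the two weights are independent. So the common constituent would be a quadratic character. By Lemma \ref{lem:irr} we would have a CM pair. Thus Theorem \ref{thm:bound} applies, for both orderings of the families.

By that theorem and Lemma \ref{lem:neutral}, a pole of $\theta_Q(\Bf_1,\Bf_2)$ has the form $P\RR_Q$, where $P\cap\II_1\neq0$ and $p\notin P$. Division by $w_{\Bf_1}$ can create poles only of this form. By Proposition \ref{prop:sym} we also have $P\cap\II_2\neq0$. Then $\RR_0/P$ is finite over $\oo$. This is impossible, since $P$ has height one and $\dim\RR_0=3$. So $\theta_Q\in\RR_Q$. The last assertion holds because $\RR_Q$ is local and $\theta_Q(0)\sim\theta$.
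\end{proof}

\section{Families with complex multiplication}\label{sec:CM}

Let $K$ be an imaginary quadratic field of discriminant $-D_K$ in which $p=\fp\bar\fp$ splits. In this section we extend scalars to the completion of $\oo^{\rm ur}$. Katz's measure $\mathcal L^\Sigma$ takes the value
\begin{equation}\label{eq:Katz}
\mathcal L^\Sigma(\xi)=\Bigl(\frac{\Omega_p}{\Omega}\Bigr)^{x-y}\Bigl(\frac{\sqrt{D_K}}{2\pi}\Bigr)^{y}\,\Gamma(x)\Bigl(1-\frac{\xi(\fp)}{p}\Bigr)\bigl(1-\xi^{-1}(\bar\fp)\bigr)L^{\Sigma\setminus\{p\}}(\xi^{-1},0)
\end{equation}
at a Hecke character $\xi$ unramified at $p$, of infinity type $(x,y)$ with $x\geq1$ and $y\leq0$ \cite{Ka,dS}.

We use the two-variable main conjecture for $K$. It is due to Rubin \cite{Ru}; see \cite[\S5]{JLK} for characters of order divisible by $p$, and \cite[Chapter III]{dS} for the passage from elliptic units to $\mathcal L^\Sigma$. In our notation it reads as follows. Let $\xi$ be the universal deformation of a character of finite order along the $\ZZ_p^2$-extension of $K$. Then the complex $\bC_\emptyset$ of $\Ind_K\xi^{-1}(1)$, with the strict condition at $\fp$ and no condition at $\bar\fp$, is generically acyclic, and $A_\emptyset\sim\mathcal L^\Sigma(\xi)$.

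\begin{prop}\label{prop:CM}
There is a rational number $\mu(K)$ with the following property. For all $\Bf_1,\Bf_2$ with complex multiplication by $K$, and every branch, $\bC_\emptyset$ is generically acyclic and $\theta(\Bf_1,\Bf_2)$ is a unit times a constant of valuation $\mu(K)$.
\end{prop}
\begin{proof}
We may take each $\II_i$ to be a power series ring. Choose induced lattices $\TT_i'\subset\TT_i$, and let $\TT'$ be the corresponding sublattice of $\TT$. It is a sum of two representations $\Ind_K\xi_j^{-1}(1)$, and $F^+$ is the sum of one inducing line from each. By the main conjecture for $K$ and base change, its complex is generically acyclic, with determinant $A'\sim\mathcal L^\Sigma(\xi_1)\mathcal L^\Sigma(\xi_2)$.

We compare $A_\emptyset$ with $A'$. They agree at horizontal primes. Let $P$ be a height-one prime of $\RR_0$. If two lattices at $P$ have a quotient $U$ killed by $P$, the orders of their determinants at $P\RR$ differ by $r(U,U^+)$, by the Euler characteristic formula. A change of the second lattice involves quotients $\TT_1\otimes B$, which have core rank $0$. A change of the first involves quotients $B\otimes\TT_2'$, which have core rank $2\dim B^+-\dim B$. So $A_\emptyset$ is independent of the second lattice. Moreover $A_\emptyset/A'$ is a unit times an element of $\Frac\II_1$ that depends only on $\Bf_1$.

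The analytic comparison is that of Hida--Tilouine \cite[\S8]{HT93}. At a crystalline point $(f,g,s)$, the characters $\xi_1,\xi_2$ have infinity types $(s,s-k-l+2)$ and $(s-l+1,s-k+1)$. Also $L(f\otimes g,s)=L(\xi_1^{-1},0)L(\xi_2^{-1},0)$. From \eqref{eq:interp} and \eqref{eq:Katz} we get
$$\mathcal L^\Sigma(\xi_1)\mathcal L^\Sigma(\xi_2)=u\cdot\Pi(f)\cdot L_p^\Sigma(f,g,s),$$
where
\begin{equation}\label{eq:Pi}
\Pi(f)=\Bigl(1-\frac{\beta_f}{p\alpha_f}\Bigr)\Bigl(1-\frac{\beta_f}{\alpha_f}\Bigr)\Bigl(\frac{\pi\Omega_p}{\Omega}\Bigr)^{2k-2}\langle f,f\rangle_{\Gamma_1(N_1)} .
\end{equation}
Here $u$ is a product of powers of $2$, $i$ and $\sqrt{D_K}$, with exponents linear in $k,l,s$. Confine $k,l,s$ to residue classes modulo $p^2-1$. The points remain Zariski dense, and $u$ is then interpolated by a unit. Fixing a suitable $(g,s)$ shows that an element $\Pi\in\Frac\II_1$ interpolates $\Pi(f)$ for almost all $f$. By density, $A'\sim\Pi\cdot L_p^\Sigma(\Bf_1,\Bf_2)$.

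Hence $\theta(\Bf_1,\Bf_2)\sim\beta(\Bf_1)$, where $\beta(\Bf_1)\in\Frac\II_1$ depends neither on $\Bf_2$ nor on the branch. Proposition \ref{prop:sym} gives $\beta(\Bf_1)\sim\beta(\Bf_2)$ in $\RR$. The two weight variables are independent. So each $\beta(\Bf_i)$ is a unit times a constant, and the two constants have the same valuation.
\end{proof}

\begin{prop}\label{prop:K0}
Let $q\equiv-1\bmod4p$ be a prime and $K_0=\QQ(\sqrt{-q})$. Then $p$ splits in $K_0$ and $\mu(K_0)=0$.
\end{prop}
\begin{proof}
The prime $p$ splits because $-q\equiv1\bmod p$. Choose an odd prime $q'\not\equiv0,1\bmod p$ that splits in $K_0$, and a prime $\mathfrak q$ above it. Since $\oo_{K_0}^\times=\{\pm1\}$, there is a ray class character $\psi$ of order prime to $p$ and conductor $\fp\mathfrak q$ whose $\fp$-component is $\omega$. Let $\Bf$ be the CM family with branch character $\psi$. Its tame level is $N=qq'$, and $p\nmid(q-1)(q'-1)$. It is residually irreducible and $p$-distinguished, so $\beta(\Bf)\sim h_\Bf/\Pi$.

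The anticyclotomic character $\psi/\psi^{\rm c}$ has order prime to $p$ and split conductor. It is non-trivial at $\fp$, and it is non-trivial over $K_0(\mu_p)$ because it ramifies at $\mathfrak q$. Under these hypotheses the congruence divisor is given by
$$h_\Bf\sim h_{K_0}\,\mathcal L(\xi_0),$$
by Hida--Tilouine and Rubin \cite{HT93,HT94,Ru}; see also \cite{Hi06}. Here $h_{K_0}$ is the class number and $\mathcal L$ is the primitive Katz measure. At the theta series $f$ of a Hecke character $\psi_f$, the character $\xi_0$ is $\mathbf N\psi_f/\psi_f^{\rm c}$, of infinity type $(k,2-k)$.

A crystalline $f$ has primitive nebentype. Rankin's residue formula and the class number formula show that $\langle f,f\rangle_{\Gamma_1(N)}$ is a $p$-adic unit times $\Gamma(k)\pi^{-k}h_{K_0}L(\xi_0^{-1},0)$. The local factors at $q$ and $q'$ that occur here are $1-1/q$ and $1-1/q'$, which are units. By \eqref{eq:Katz} and \eqref{eq:Pi}, $\Pi(f)$ has the same valuation as $h_{K_0}\mathcal L(\xi_0)$. So $\mu(K_0)=0$.
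\end{proof}

\section{Congruences and the main conjecture at Eisenstein primes}\label{sec:cong}

Fix a Hida family $\Bf$ over $\II$ and a branch $a$. We always take $\Sigma$ large enough for the finitely many forms under discussion.

\subsection{Congruences between $p$-adic $L$-functions}
Let $g=\sum a_nq^n$ be an eigenform of weight $l\geq1$ and level prime to $p$, either cuspidal or Eisenstein. Hida's construction gives a function $L_p^\Sigma(\Bf,g)$ on $\II[[\Gamma]]$; see \cite{Hi88} and \cite[\S5]{LLZ}. One multiplies $\sum_{(n,\Sigma)=1}a_nq^n$ by an Eisenstein family with integral coefficients. One then applies the ordinary projector, the trace from an auxiliary tame level, an Atkin--Lehner operator and $\lambda_\Bf$, and multiplies by a unit. The Eisenstein family and the unit depend on $g$ only through $l$ and the auxiliary level.

The Rankin unfolding behind \eqref{eq:interp} does not need $g$ to be cuspidal. If $g$ is a specialization of a family $\Bg$, possibly in weight one, then $L_p^\Sigma(\Bf,g)$ is the specialization of $L_p^\Sigma(\Bf,\Bg)$.

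For Dirichlet characters $\eta_1,\eta_2$ of conductor prime to $p$ with $\eta_1\eta_2(-1)=(-1)^l$, let $E_l(\eta_1,\eta_2)$ be the Eisenstein series with coefficients $\sum_{d\mid n}\eta_1(n/d)\eta_2(d)d^{l-1}$.

\begin{lemma}\label{lem:an}
\begin{enumerate}
\item The function $h_\Bf L_p^\Sigma(\Bf,g)$ is integral. Suppose that $g$ and $g'$ have the same weight, and that their coefficients of index prime to $\Sigma$ agree modulo $\varpi$. Then $h_\Bf L_p^\Sigma(\Bf,g\otimes\chi)\equiv h_\Bf L_p^\Sigma(\Bf,g'\otimes\chi)\bmod\varpi$ for every Dirichlet character $\chi$ of conductor prime to $\Sigma$.
\item Let $\varepsilon$ be an odd quadratic character of conductor prime to $p$, and let $l\geq3$. Put $G=E_l(\eta_1,\eta_2)$ and $G_i=E_1(\eta_i,\eta_i\varepsilon)$. Then
$$L_p^\Sigma(\Bf,G,s)\,L_p^\Sigma(\Bf,G\otimes\varepsilon,s)=\pm L_p^\Sigma(\Bf,G_1,s)\,L_p^\Sigma(\Bf,G_2,s-l+1).$$
\end{enumerate}
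\end{lemma}
\begin{proof}
Part (1) follows from the construction, carried out at a common auxiliary level. For (2), compare the values \eqref{eq:interp} at crystalline points. On both sides the $L$-values multiply to
$$L(f\otimes\eta_1,s)\,L(f\otimes\eta_1\varepsilon,s)\,L(f\otimes\eta_2,s-l+1)\,L(f\otimes\eta_2\varepsilon,s-l+1),$$
and the factors $\mathcal E$ match in the same way. Both sides contain $\Gamma(s)^2\Gamma(s-l+1)^2$ and the same powers of $\pi$ and $2$. The powers of $-i$ differ by $(-1)^{l-1}$.
\end{proof}

\subsection{Test points}
For a representation $W$ of $G_\Sigma$ on a free $\oo$-module of rank two, let $\bC_Q(W)$ and $A_Q(W)$ be the objects over $\II_Q$ attached to $T=\TT_\Bf\otimes W(\omega^{-a})$ and $T^+=F^+\TT_\Bf\otimes W(\omega^{-a})$. The next lemma takes the place of the hypothesis $\mu=0$.

\begin{lemma}\label{lem:test}
Let $W_1,\dots,W_t$ be such representations. There are a set $Q$ and a point $z:\II_Q\to\overline\ZZ_p$, sending each $1+X_\fl$ to a non-trivial root of unity, with the following properties.
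\begin{enumerate}
\item Each $\bC_Q(W_j)\otimes_z\overline\QQ_p$ is acyclic. The values at $z$ of $w_\Bf$ and of the $A_Q(W_j)$ have valuation less than $v(\varpi)/4$.
\item If two direct sums of the $W_j$ have isomorphic semisimplified reductions, then the corresponding products of the $A_Q(W_j)$ agree modulo $\varpi$ up to a unit.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the pairs $V_\Bf(P)\otimes\overline W(\omega^{-a})$, where $P$ is a height-one prime of $\II$ above $p$ and $\overline W$ is a constituent of some $W_j/\varpi$. They are neutral by Lemma \ref{lem:neutral}. Choose $Q$ for them by Corollary \ref{cor:generic}. The complexes of the $\overline W$ are then perfect and generically acyclic over $\II_Q/\varpi$, a ring without embedded primes. Determinants are multiplicative in exact triangles, and $A_Q(W_j)\in\II_Q$ by \eqref{eq:Aint}. This proves (2).

Choose $x\in\II_Q$ that kills the cohomology of all the $\bC_Q(W_j)$ and lies in no height-one prime above $p$. The ring $\II_Q$ is finite over the power series ring over $\oo$ in the weight variable, the cyclotomic variable and the $X_\fl$. The norm of $x\,w_\Bf\prod_jA_Q(W_j)$ to this ring is non-zero modulo $\varpi$. Substitute numbers $\zeta-1$ for the variables, where the $\zeta$ are $p$-power roots of unity of large and rapidly increasing orders. Then the lexicographically least monomial with a unit coefficient dominates, and the norm has arbitrarily small valuation. Any extension $z$ of such a point to $\II_Q$ satisfies (1).
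\end{proof}

Given $Q$ and $z$, let $y$ be the restriction of $z$ to $\II[[\Gamma]]$. For large $n$ put $\chi_n=\prod_\fl z(1+X_\fl)^{\lambda_{\fl,n}}$. This is a Dirichlet character of conductor $m_n$. Let $g$ be a specialization of a Hida family $\Bg$ as above, and suppose that $W(g)=\TT_\Bg\otimes_g\oo$ is one of the $W_j$. Define the \emph{defect}
$$d(g)=\lim_\UU v\bigl(H_\Bf L_p^\Sigma(\Bf,g\otimes\chi_n)(y)\bigr)-v\bigl(A_Q(W(g))(z)\bigr).$$

\begin{lemma}\label{lem:defect}
If $(\Bf,\Bg)$ is not a CM pair, then $d(g)\geq0$. If it is a CM pair for $K$, then $d(g)=\mu(K)$. In both cases $d(g)=0$ if and only if $\theta(\Bf,\Bg)$ is a unit.
\end{lemma}
\begin{proof}
In the first case, \eqref{eq:Lchi} shows that $d(g)$ is the valuation of $\theta_Q(\Bf,\Bg)$ at a point of $\RR_Q$ above $(z,g)$. We conclude by Theorem \ref{thm:div}.

In the second case, apply Proposition \ref{prop:CM} to $(\Bf,\Bg\otimes\chi_n)$, with $\Sigma$ enlarged by the primes dividing $m_n$. The Euler factors at these primes are trivial, and the determinant does not depend on the second lattice. It remains to compare the fibre at $(y,g)$ of the complex of this pair with the fibre of $\bC_Q(W(g))$ at $z$. Both are perfect over a discrete valuation ring, and the second has finite cohomology. For each $k$, their reductions modulo $p^k$ have isomorphic cohomology for $\UU$-almost all $n$. Taking $k$ large, we see that their determinants have the same valuation.
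\end{proof}

The definition and the lemma apply equally to a Tate twist $W(g)(j)$. The $L$-function is then evaluated at $s-j$, and $\theta$ is taken on the branch $a-j$.

\begin{thm}\label{thm:inv}
Whether $\theta(\Bf_1,\Bf_2)$ is a unit depends only on the branch and on the unordered pair $\{\bar\rho_1,\bar\rho_2\}$.
\end{thm}
\begin{proof}
By Proposition \ref{prop:sym} it suffices to change the second family. Let $\Bg$ and $\Bg'$ have the same residual representation, and suppose that $\theta(\Bf,\Bg)$ is a unit. The residual determinant fixes the crystalline weights modulo $p-1$. So the two families have crystalline points $g,g'$ of the same weight. Apply Lemma \ref{lem:test} to $W(g)$ and $W(g')$. Their determinants then have the same valuation at $z$.

Since $d(g)=0$, the value $h_\Bf L_p^\Sigma(\Bf,g\otimes\chi_n)(y)$ has valuation less than $v(\varpi)$ for $\UU$-almost all $n$. By Lemma \ref{lem:an}(1), the value for $g'$ has the same valuation. Hence $d(g')=0$, and $\theta(\Bf,\Bg')$ is a unit.
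\end{proof}

\subsection{The Eisenstein case}
Let $K$ be as in Section \ref{sec:CM}, with quadratic character $\varepsilon$. Let $\Psi_K$ be the tautological character of the $\ZZ_p$-extension of $K$ unramified outside $\fp$. For a Dirichlet character $\eta$ of conductor prime to $p$, let $\Bh_{K,\eta}$ be the CM family with Galois representation $\Ind_K\Psi_K\otimes\eta$. It is residually reducible. Away from $\Sigma$, its specialization at $\Psi_K=1$ is $E_1(\eta,\eta\varepsilon)$.

\begin{prop}\label{prop:transfer}
Suppose that, for some $K$, the element $\theta(\Bf,\Bh_{K,\eta})$ is a unit for every $\eta$ and every branch. Then $\theta(\Bf,\Bg)$ is a unit for every residually reducible $\Bg$ and every branch.
\end{prop}
\begin{proof}
Choose a crystalline point $g$ of $\Bg$ of weight $l\geq3$. Since $g$ is ordinary, its residual representation is the reduction of $\eta_1\oplus\eta_2\omega^{l-1}$ for some characters $\eta_i$ of conductor prime to $p$. So $g$ is congruent to $G=E_l(\eta_1,\eta_2)$ away from $\Sigma$. Regard $G_i=E_1(\eta_i,\eta_i\varepsilon)$ as a specialization of $\Bh_{K,\eta_i}$. Apply Lemma \ref{lem:test} to
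$$W(g),\qquad W(g\otimes\varepsilon),\qquad W(G_1),\qquad W(G_2)(l-1).$$
The sum of the first two and the sum of the last two have the same residual constituents. So the two products of determinants have the same valuation at $z$.

By Lemma \ref{lem:an}, applied with $\eta_i\chi_n$ in place of $\eta_i$, we have modulo $\varpi$
$$h_\Bf^2\,L_p^\Sigma(\Bf,g\otimes\chi_n,s)\,L_p^\Sigma(\Bf,g\otimes\varepsilon\chi_n,s)\equiv\pm h_\Bf^2\,L_p^\Sigma(\Bf,G_1\otimes\chi_n,s)\,L_p^\Sigma(\Bf,G_2\otimes\chi_n,s-l+1).$$
By hypothesis the defects attached to $W(G_1)$ and $W(G_2)(l-1)$ vanish. Hence the right side has valuation less than $v(\varpi)$ at $y$ for $\UU$-almost all $n$, and the left side has the same valuation. It follows that
$$d(g)+d(g\otimes\varepsilon)=0 .$$
By Lemma \ref{lem:defect}, either both terms are non-negative or they are equal. So $d(g)=0$.
\end{proof}

\begin{thm}\label{thm:main}
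Suppose that $\bar\rho_1$ and $\bar\rho_2$ are reducible over an imaginary quadratic field $K$ in which $p$ splits. Then $\theta(\Bf_1,\Bf_2)$ is a unit on every branch.
\end{thm}
\begin{proof}
Suppose first that $\bar\rho_1$ and $\bar\rho_2$ are reducible. Take $K_0$ as in Proposition \ref{prop:K0}. We deduce in turn that the following elements are units, for all $\eta,\eta'$ and all branches:
\begin{enumerate}
\item $\theta(\Bh_{K_0,\eta},\Bh_{K_0,\eta'})$, by Propositions \ref{prop:CM} and \ref{prop:K0};
\item $\theta(\Bh_{K_0,\eta},\Bf_1)$, by Proposition \ref{prop:transfer} with $\Bf=\Bh_{K_0,\eta}$;
\item $\theta(\Bf_1,\Bh_{K_0,\eta})$, by Proposition \ref{prop:sym};
\item $\theta(\Bf_1,\Bf_2)$, by Proposition \ref{prop:transfer} with $\Bf=\Bf_1$.
\end{enumerate}

Apply this case to the pair $(\Bh_{K,1},\Bh_{K,1})$. It gives $\mu(K)=0$ for every $K$. So $\theta$ is a unit for every CM pair. By Propositions \ref{prop:transfer} and \ref{prop:sym}, it is also a unit when one family has complex multiplication and the other is residually reducible.

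Finally, suppose that some $\bar\rho_i$ is irreducible. Then it is induced from a character of $G_K$, which is unramified at one prime above $p$ by ordinarity. So $\bar\rho_i$ is the residual representation of a family with complex multiplication by $K$. Theorem \ref{thm:inv} reduces us to the cases already treated.
\end{proof}

The following consequence completes the proof of Theorem A.

\begin{cor}\label{cor:CM}
For a CM pair, the module $\XX$ is torsion and $\chr_\RR(\XX)=(H_{\Bf_1}L_p(\Bf_1,\Bf_2))$.
\end{cor}
\begin{proof}
Combine Proposition \ref{prop:CM} and Theorem \ref{thm:main}.
\end{proof}

\end{document}
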